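\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Degree sets of quasisimple classical groups]
{Quasisimple classical groups\\ and their sets of character degrees}
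\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite quasisimple group is known to be determined by its character
degrees counted with multiplicity. We drop the multiplicities. For all
but finitely many quasisimple classical groups $H$, we find every
finite group with the same set of degrees as $H$. Apart from two
explicit families, these are the central products of $H$ with abelian
groups. It follows that, up to finitely many groups, Huppert's
conjecture fails exactly for $\PSL_{q-1}(q)$ with $q$ a Fermat prime
and for $\PSU_{q+1}(q)$ with $q$ a Mersenne prime.
\end{abstract}

\maketitle

\section{Introduction}

The complex group algebra of a finite group records the degrees of its
irreducible characters together with their multiplicities.
Nguyen~\cite{Nguyen} proved that this information determines a
quasisimple classical group $H$ whenever $H/Z(H)$ is neither
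$\PSL_3(4)$ nor $\PSU_4(3)$. The corresponding theorem for all
quasisimple groups was completed by Bessenrodt, Nguyen, Olsson and
Tong-Viet~\cite{BNOT}. It does not extend to almost simple
groups~\cite{BY}.

The \emph{set} $\cd(G)$ of degrees is a much weaker invariant, which
does not even give the order of $G$. Huppert~\cite{Huppert}
conjectured that if $\cd(G)=\cd(S)$ with $S$ nonabelian simple, then
$G$ is the direct product of $S$ and an abelian group. Hung, Majozi,
Tong-Viet and Wakefield~\cite{HMTW} proposed the analogue, with central
products, for quasisimple groups whose simple quotient has cyclic Schur
multiplier, and proved it for $\SL_2(q)$ and $\SL_3(q)$.

Huppert's conjecture holds for alternating groups~\cite{BTZ}, for
sporadic groups and exceptional groups of Lie type (see~\cite{TV}), and
for some classical groups of small rank, such as $\PSL_4(q)$ with
$q\geq13$~\cite{NTW}. For classical groups of larger rank it has
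remained open, even under the extra hypothesis $|G|=|S|$
(see~\cite[Problem~2.4]{Vasilev}). Very recently Wang and
Zheng~\cite{WZ} showed that it fails for $\PSL_4(5)$; we follow the
account of their result in~\cite[\S3]{BY}.

We decide both conjectures for all but finitely many classical groups.
Write $\PSL^+=\PSL$ and $\PSL^-=\PSU$. When $S=\PSL_n^\ep(q)$ has even
index in $\PGL_n^\ep(q)$, let $S.2$ be the subgroup of $\PGL_n^\ep(q)$
containing $S$ with index $2$.

\begin{theorem}\label{main}
There is an absolute constant $c_0$ with the following property. Let
$H$ be a quasisimple group such that $S=H/Z(H)$ is a classical group of
order greater than $c_0$, and let $G$ be a finite group. Then
$\cd(G)=\cd(H)$ if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $G'\cong H$ and $G=G'Z(G)$;
\item[(ii)] $G'$ and $H$ are $\Omega_8^+(q)$ and $\Spin_8^+(q)$ in some
order, $q$ is odd, and $G=G'Z(G)$;
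\item[(iii)] $H=S=\PSL_n^\ep(q)$, where $n=q-\ep$ is a power of $2$,
and $G'\cong S$ and $G/Z(G)\cong S.2$.
\end{enumerate}
\end{theorem}

The family in (iii) exists without any assumption on the order.

\begin{theorem}\label{family}
Let $S=\PSL_n^\ep(q)$, where $n=q-\ep\geq4$ is a power of $2$ and
$(n,q)\neq(4,3)$. Then $\cd(S.2)=\cd(S)$, so Huppert's conjecture
fails for $S$.
\end{theorem}

These groups are $\PSL_8(9)$, the groups $\PSL_{q-1}(q)$ for Fermat
primes $q\geq5$, and the groups $\PSU_{q+1}(q)$ for Mersenne primes
$q\geq7$. The smallest is the example of Wang and Zheng.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] Outside Theorem~\ref{family}, Huppert's conjecture fails
for at most finitely many simple groups. Thus it fails for infinitely
many simple groups if and only if there are infinitely many Fermat or
Mersenne primes.
\item[(b)] With finitely many exceptions, every nonabelian simple
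group, and every quasisimple classical group other than $\Spin_8^+(q)$
with $q$ odd, is determined by its order and its set of degrees.
\end{enumerate}
\end{corollary}

The exclusion in (b) is necessary, as $\Omega_8^+(q)\times C_2$ shows.
We have not computed $c_0$, and we do not know whether there are
further counterexamples of order below it.

The proof of Theorem~\ref{main} has two parts. The following is the
part that depends on the type of $S$.

\begin{proposition}\label{key}
Let $H$ and $S$ be as in Theorem~\ref{main}, and let $\cd(G)=\cd(H)$.
Suppose that $G'$ is a perfect central extension of $S$, that
$C_G(G')=Z(G)$, and that $G$ induces only inner-diagonal automorphisms
on $S$. Then one of \textup{(i)--(iii)} holds.
\end{proposition}

We prove it in Sections~\ref{sec-linear}, \ref{sec-symplectic}
and~\ref{sec-orthogonal}. Section~\ref{sec-main} shows that its extra
hypotheses follow from $\cd(G)=\cd(H)$. The outline of that reduction
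is Huppert's~\cite{Huppert}. The Steinberg character and Zsigmondy
primes are used as in~\cite{Nguyen,TV}, and simple groups are
recognized by Artin's invariants, as in~\cite{KLST}. The usual
case-by-case study of maximal subgroups is replaced by a count of
characters (Lemma~\ref{module}) in the spirit of the $k(GV)$ problem.
A related comparison of a simple group with its covers, for codegrees,
appears in~\cite{HM}. We use the following notation.

\medskip
\begin{tabular}{ll}
Notation & Meaning\\\hline
$b(G)$ & the largest member of $\cd(G)$\\
$q=p^f$, $l$ & the field size and the untwisted rank of $S$\\
$X$ & the simply connected group with $X/Z(X)=S$\\
$q^N$, $A$, $d$ & $|X|_p$, $|X|_{p'}$ and $|Z(X)|$\\
$\St_L$ & the Steinberg character of a group $L$ of Lie type\\
$\Phi_e$ & the $e$th cyclotomic polynomial\\
$m_r$, $m_{r'}$ & the $r$-part and the $r'$-part of an integer $m$\\\hline
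\end{tabular}

\section{Character degrees of quasisimple classical groups}
\label{sec-degrees}

Theorem~\ref{main} is known for $S=\PSL_2(q)$~\cite{Huppert,HMTW}. So
let $S$ be $\PSL_n^\ep(q)$ with $n=l+1\geq3$, or $\PSp_{2l}(q)$ with
$l\geq2$, or $\Omega_{2l+1}(q)$ with $l\geq3$ and $q$ odd, or
$P\Omega_{2l}^\ep(q)$ with $l\geq4$. A sequence of such groups with
$|S|\to\infty$ has a subsequence of one of two kinds.
\begin{description}
\item[Case I] $l\to\infty$, with no restriction on $q$.
\item[Case II] The type and rank are fixed, and $q\to\infty$.
\end{description}
It suffices to rule out sequences of counterexamples of these kinds.
Accordingly, except in the proof of Theorem~\ref{family}, all
statements refer to sufficiently late terms of such a sequence, and we
pass to subsequences freely. In particular $X$ is the Schur cover of
$S$, so $\cd(S)\subseteq\cd(H)\subseteq\cd(X)$. In estimates, $c$
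denotes a positive constant.

We use Zsigmondy's theorem in this form. If $|Q|\geq2$, $e\geq3$ and
$(Q,e)\neq(2,6),(-2,3)$, there is a prime $\ell_e(Q)>e$ modulo which
the integer $Q$ has order $e$. We write $\ell_e=\ell_e(q)$.

\begin{lemma}\label{known}
\begin{enumerate}
\item[(i)] \textup{\cite{TZ}} Every nontrivial degree of $X$ is at
least $q^l/4$, and at most two are at most $q^{6l/5}$. If
$S=\Omega_{2l+1}(q)$, they are all at least $q^{2l-2}/2$.
\item[(ii)] \textup{\cite[Theorem~1.1]{MZ}, \cite[Lemma~2.4]{Nguyen}}
A prime power degree of $X$ either equals $q^N$, or is prime to $p$ and
at most $2q^l$. No proper multiple of $q^N$ lies in $\cd(X)$.
\item[(iii)] \textup{\cite{LMT,Seitz}} We have $b(X)\leq Bq^N$, where
$B=O((1+\log l)^3)$. The same bound holds for all groups of Lie type.
In Case II we may take $B=1+o(1)$.
\end{enumerate}
\end{lemma}

We recall Lusztig's parametrization (see~\cite{GM,Lusztig}). Let $X^*$
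be the finite adjoint group dual to $X$, and let $S^*$ be its derived
subgroup. Then $\Irr(X)$ is partitioned into series $\mathcal E(s)$,
indexed by the semisimple classes of $X^*$. The central character of a
member of $\mathcal E(s)$ corresponds to $sS^*$ under an isomorphism
$\Irr(Z(X))\cong X^*/S^*$.

Let $C_s$ be the group of rational points of the connected centralizer
of $s$. The number $j(s)=|C_{X^*}(s):C_s|$ divides $d$. Every
$\chi\in\mathcal E(s)$ has degree
\begin{equation}\label{degree}
\chi(1)=\frac{A\,\psi(1)}{j\,|C_s|_{p'}},
\end{equation}
where $\psi$ is a unipotent character of $C_s$ and $j\mid j(s)$. The
series contains $j(s)$ \emph{semisimple} characters, of degree
$A/(j(s)|C_s|_{p'})$. They form one orbit under the group of outer
diagonal automorphisms, which has order $d$.

Unless $X=\Sp_{2l}(2)$, all characters of $p'$-degree are semisimple.
The nontrivial unipotent characters of odd degree of $\Sp_{2l}(2)$ have
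degrees of the form $(2^l\pm1)(2^{l-1}\pm1)/(2\pm1)$. For both facts
see~\cite[Theorem~6.8]{Malle}.

Up to isogeny, $C_s$ is a product of \emph{factors}. If
$S=\PSL_n^\ep(q)$, they are groups $\GL_m^{\ep^k}(q^k)$ with
$\sum km=n$, and the product is taken modulo scalars. In the other
types they are groups $\GL_m^\pm(q^k)$, together with at most two
symplectic or orthogonal groups over $\mathbb F_q$ or a single one over
$\mathbb F_{q^2}$. By the \emph{rank} of a factor over
$\mathbb F_{q^k}$ we mean $k$ times its absolute rank; in these types
the ranks add up to $l$.

If $\psi$ is a unipotent character of a factor $R$ over
$\mathbb F_{q^k}$, the hook formula~\cite{GM,Olsson} reads
\begin{equation}\label{hook}
|R|_{p'}/\psi(1)_{p'}=2^v\prod_h(q^{kh}\pm1),\qquad v\geq0.
\end{equation}
Here $h$ runs over the lengths of the hooks and cohooks of the
partition or symbol of $\psi$. For $S=\PSL_n^\ep(q)$ the terms are
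$|(\ep q)^{kh}-1|$. A hook or cohook consists of an occupied position
and a lower vacant position. A position halfway between them is either
occupied or vacant. Hence a length $h\geq2$ is always accompanied by
another length which is at least $\lfloor h/2\rfloor\geq h/3$.

Fix a maximal torus $T$ of $X$ and an integer $a$ as follows:
\[
(|T|,a)=\begin{cases}
((q^n-\ep^n)/(q-\ep),\,n)&\text{if }S=\PSL_n^\ep(q),\\
((q^{l-1}+1)(q+1),\,l-1)&\text{if }S=P\Omega_{2l}^+(q),\\
(q^l+1,\,l)&\text{otherwise.}
\end{cases}
\]
Put $x_0=A/|T|$, so that $x_0\geq cq^N$.

\begin{lemma}\label{maximal}
\begin{enumerate}
\item[(i)] No proper multiple of $x_0$ lies in $\cd(X)$.
\item[(ii)] Every $\lambda\in\Irr(Z(X))$ lies under an irreducible
character of degree $x_0$.
\item[(iii)] Every automorphism of $S$ that is not inner-diagonal moves
some irreducible character of $S$ of degree $x_0$.
\end{enumerate}
\end{lemma}

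\begin{proof}
(i) In Case II we have $x_0=(1+o(1))q^N$, and Lemma~\ref{known}(iii)
applies. In Case I, let $\chi\in\mathcal E(s)$ have degree $ux_0$, so
that $u=O(B)$. Let $\ell=\ell_n(\ep q)$ for $\PSL_n^\ep(q)$, and
$\ell=\ell_{2a}$ otherwise. As $\ell>u$, this prime divides
$A/\chi(1)_{p'}=|T|/u_{p'}$. It therefore divides a term $q^{kh}\pm1$
of \eqref{hook}, and so $kh\geq a$. If $h\geq2$, the accompanying hook
gives
\[
A/\chi(1)_{p'}\geq(q^a-1)(q^{a/3}-1)/(q+1)>|T|,
\]
which is impossible. Hence $k\geq a$, and the factor in question is a
cyclic torus of rank $a$. For $P\Omega_{2l}^+(q)$ the remaining plane
has minus type. In all cases $C_s$ is a torus of order $|T|$, whence
$\chi(1)\leq x_0$.

(ii) and (iii). Let $W$ be the relative Weyl group of $T$; it has order
$O(l)$. If $\theta\in\Irr(T)$ has trivial stabilizer in $W$, the
Deligne--Lusztig character $\pm R_T(\theta)$ is irreducible of degree
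$x_0$ and lies over $\theta|_{Z(X)}$. It determines the pair
$(T,\theta)$ up to conjugacy.

In (iii) we may take an automorphism $\sigma$ of prime order modulo
inner-diagonal automorphisms, and assume that it normalizes $T$. There
are $|T|/d$ characters $\theta$ over each $\lambda$. We count those
fixed by an element of $(W\setminus\{1\})\cup W\sigma$.

In Case II, after replacing $\sigma$ by a suitable power, each such
element acts on the character lattice either nontrivially with finite
order, or with eigenvalues of modulus in $(1,\sqrt q\,]$. It fixes
$O(q^{l-1})$ characters, which is negligible.

In Case I, elements of $T$ are described up to isogeny by an eigenvalue
$\alpha$ with $\alpha^{q^a}=\alpha^{\pm1}$, together with an element of
$\SO_2^-(q)$ if $S=P\Omega_{2l}^+(q)$. The group generated by $W$ and
the field and graph automorphisms acts through maps
$\alpha\mapsto\alpha^{\pm p^i}$ with $|i|\leq fa/2$. This action is
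faithful, except that for $P\Omega_{2l}^+(q)$ its kernel is generated
by a reflection inverting $\SO_2^-(q)$. An element acting nontrivially
on $\alpha$ fixes $O(q^{a/2+1})$ characters, and the total is again
negligible. The reflection is not in $W$. It acts nontrivially on
$T/Z(X)$ because $q+1\geq3$, so it fixes at most half of
$\Irr(T/Z(X))$. Both assertions follow.
\end{proof}

\begin{lemma}\label{lcm}
If $y>1$ is a $p'$-degree of $X$, then $S$ has a $p'$-degree $x$ with
$\mathrm{lcm}(x,y)>b(X)$.
\end{lemma}

\begin{proof}
In Case II, $S$ has the degree $A/|U|=(1+o(1))q^N$ for every maximal
torus $U$. If the lemma fails, $y$ divides all these degrees. As
polynomials in $q$ they have no common factor, since each Sylow
$\Phi_e$-torus lies in a maximal torus. So $y$ is bounded, contrary to
Lemma~\ref{known}(i).

In Case I, let $\Pi=\{\ell_n(\ep q),\ell_{n-1}(\ep q)\}$ if
$S=\PSL_n^\ep(q)$. Otherwise let $e$ be the odd one of $l-1$ and $l-2$,
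and let $\Pi$ consist of those of
$\ell_{2l},\ell_{2l-2},\ell_l,\ell_e$ that divide $|X|$.

We claim that some $\ell\in\Pi$ divides $y$. For unipotent characters
this follows from the degrees listed above. So let $y$ belong to
$\mathcal E(s)$ with $s\neq1$, and suppose that the claim fails. By
\eqref{degree}, no member of $\Pi$ divides $|X^*:C_s|$. For
$\PSL_n^\ep(q)$ this forces a single factor, with $k\mid n$ and
$k\mid n-1$, so $s=1$. In the other types, $\ell_{2l-2}$ and $\ell_e$
divide the order of one factor of rank at least $l-1$. The first prime
excludes $\GL_m(q^k)$. The second excludes $\GU_m(q^k)$ and the
symplectic and orthogonal groups over $\mathbb F_{q^2}$. So the factor
is symplectic or orthogonal over $\mathbb F_q$. But then $\ell_l$ or
$\ell_{2l}$ divides $|X^*:C_s|$. This proves the claim.

It now suffices to find a semisimple character of $S$ of degree
$x\geq cq^N$ prime to $\ell$, for then $\ell x>Bq^N$. For
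$\PSL_n^\ep(q)$, use an element of order $\ell$. In the other types, a
Sylow $\ell$-subgroup of $X^*$ lies in a maximal torus isogenous to
$U_1\times U_2$, where $U_1$ is a product of one or two cyclic tori of
rank at least $l/2$, and $U_2$ has rank at most $2$. For almost all
$t\in S^*$ in this torus, $C_t$ is isogenous to $U_1\times R$ with $R$
of rank at most $2$. If $q\to\infty$ we can arrange $R=U_2$, and if $q$
is bounded then so is $|R|$. Thus $|C_t|_{p'}=O(q^l)$ and $j(t)\leq4$,
as required.
\end{proof}

In the next three sections, apart from the proof of
Theorem~\ref{family}, we assume the hypotheses of
Proposition~\ref{key}. Put $E=G/G'Z(G)$, a group of outer diagonal
automorphisms. By Clifford theory, a character of $G$ over
$\chi\in\Irr(G')$ has degree $u\chi(1)$, where $u$ divides $|E|$ and is
a multiple of the length of the $E$-orbit of $\chi$. If $E$ is cyclic,
$u$ equals that length. The proposition is trivial if $d=1$, so we
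assume $d>1$.

\section{Linear and unitary groups}\label{sec-linear}

Let $S=\PSL_n^\ep(q)$ and $Q=\ep q$. Write $\mu_m$ for the group of
$|m|$th roots of unity in $\overline{\mathbb F}_q$, and put
$\Gamma=\mu_{Q-1}$. A semisimple class $s$ of $\GL_n^\ep(q)$ is a
multiset of $n$ eigenvalues stable under $\alpha\mapsto\alpha^Q$. An
orbit of size $k$ occurring $m$ times is a \emph{part} $(k,m)$, and it
contributes the \emph{lengths} $k,2k,\dots,mk$. Let $\kappa(s)$ be the
product of the numbers $|Q^h-1|$ over all lengths $h$ of $s$.

The semisimple characters of $X$ attached to $s$ have degree
\[
\frac{\tilde A}{\kappa(s)j(s)},\qquad \tilde A=(q-\ep)A,
\]
and $j(s)$ is the order of the stabilizer of the multiset in $\Gamma$.
Their central character corresponds to $\det s$ in $\Gamma/\Gamma^d$.
A general irreducible character of $\GL_n^\ep(q)$ is given by $s$ and a
partition of each multiplicity. Its restriction to $X$ is multiplicity
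free, and the number of constituents is the order of the stabilizer of
these data in $\Gamma$.

\begin{proof}[Proof of Theorem~\ref{family}]
Here $|\Gamma|=d=n$, so the characters of $S$ are those with
$\det s=1$. Such a character is moved by $S.2$ exactly when its
$\PGL_n^\ep(q)$-orbit has length $n$. The eigenvalues then form a coset
of $\Gamma$ with product $1$, so they are the roots of $z^n+1$. These
fall into $n/2$ orbits $\{\alpha,-\alpha\}$. Hence all the moved
characters have degree
\[
x=\frac{\tilde A}{n(q^2-1)^{n/2}},
\]
and they give the degree $2x$ in $S.2$. All other characters of $S$
extend to $S.2$. It remains to show that $x$ is also the degree of an
invariant character, and that $2x\in\cd(S)$.

As $(n,q)\neq(4,3)$, the number $q+\ep=n+2\ep$ has an odd prime
divisor. Let $\beta$ be a root of unity of that order. The sets
$O_\gamma=\{\gamma\beta,\gamma\beta^{-1}\}$, for $\gamma\in\Gamma$, are
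$n$ distinct orbits, and the product of the members of $O_\gamma$ is
$\gamma^2$.

First take $n/2-1$ of these orbits and a double eigenvalue
$\alpha\in\Gamma$, with $\alpha$ chosen so that $\det s=1$. Then
$j(s)=1$ and $\kappa(s)=(q-\ep)(q^2-1)^{n/2}$. This gives an invariant
character of degree $x$. Next take the orbits $O_\gamma$ with
$\gamma\in\mu_{n/2}$. Then $\det s=1$, $j(s)=n/2$ and
$\kappa(s)=(q^2-1)^{n/2}$, which gives the degree $2x$.

Finally, $S.2$ has trivial center, so it is not the direct product of
$S$ and an abelian group.
\end{proof}

\begin{lemma}\label{linear}
Proposition~\ref{key} holds for linear and unitary groups.
\end{lemma}

\begin{proof}
We shall meet equations
\begin{equation}\label{coincidence}
\kappa(s')\,i=\kappa(s)\,j\qquad\text{with } i\mid d,\ j\mid d.
\end{equation}
In Case II such an equation is a polynomial identity, so $s$ and $s'$
have the same lengths and $i=j$. In Case I they have the same lengths
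$h\geq4$, with multiplicity: otherwise $\ell_h(Q)$ gives a
contradiction at the largest discrepancy. (Note that $Q\neq2$, as
$d>1$.) If $q>2$, the same is true for $h=3$.

\medskip
(i) Suppose that a prime $r$ divides $|E|$. Every $p'$-degree of $G$
has the form $\tilde A/(\kappa(s')i)$ with $i$ dividing $d/|E|$. Put
$j=d_r$ and $m=n/j$, and let $s$ have characteristic polynomial
$(z^j+(-1)^j)^m$. Then $\det s=1$ and $j(s)=j$. There are $j/k$ parts,
all equal to $(k,m)$, where $k\in\{1,2\}$ and $k=1$ if $r$ is odd.
Since $\cd(S)\subseteq\cd(G)$, equation \eqref{coincidence} holds with
$i_r<j$. Thus $\kappa(s')\neq\kappa(s)$, and we are in Case I.

Assume that $m\geq5$. The largest length of $s'$ is $km$, and it occurs
$j/k$ times. So $s'$ has $j/k$ parts $(k',m')$ with $k'm'=km$, and no
other parts. Comparing the lengths $km-1$ and $km-k$ gives $k'=k$ for
each part. Then $\kappa(s')=\kappa(s)$, a contradiction.

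Hence $m\leq4$, so that $j$ and $q$ tend to infinity. Only the lengths
$1$ and $2$ can differ, and therefore
\[
(q-\ep)^v(q+\ep)^w=j/i
\]
for some integers $v$ and $w$. Suppose that $q+\ep$ is a power of $2$.
Then $(q-\ep)_2=2$ and $r$ is odd. The $r$-parts give $v=1$, and the
$2$-parts give $2(q+\ep)^w\in\{1,\frac12\}$, which is impossible. So
$q+\ep$ has an odd prime divisor, and $w=0$. The $r$-parts now give
$v\geq1$, and since $j\leq q-\ep$ we get $v=1$ and $j=q-\ep$. Thus $s'$
has the lengths of $s$ and one additional length $1$.

No class has more than $n$ lengths, and $s$ has $n/k$ of them. So
$k=2$ and $r=2$. As before, every part of $s'$ has $k'm'=2m$, and now
one of them has $k'=1$. Since $3$ is not a length of $s$, it follows
that $m=1$. We have shown that $n=q-\ep$ is a power of $2$.

If $H\neq S$, the central character of order $2$ belongs to $H$. We may
then repeat the argument with $z^n-1$, which has determinant $-1$ and
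$k=1$, and reach a contradiction. If $|E|\geq4$, use $(z^{n/2}-1)^2$
instead. This gives $(q-\ep)^v=n/(2i)$ with $1<n/(2i)<q-\ep$, again a
contradiction. So $H=S$ and $G/Z(G)\cong S.2$.

\medskip
(ii) Let $r^b>1$ be a prime power dividing $d$. We construct a
character of $X$ whose central character has order $r^b$, such that
every character of the same degree has a central character of order
divisible by $r^b$.

Put $m=d_r/r^b$ and $k=n/m$, so that $r\mid k$. Leave aside for now the
case $r=2$, $Q\equiv3$ and $k\equiv2\pmod4$. Then
$|Q^k-1|_r=r|Q^{k/r}-1|_r$. Suppose that $s$ has the single part
$(k,m)$, with eigenvalue $\alpha$. We have $r\mid j(s)$ if and only if
$\alpha^{Q^{k/r}-1}$ has order $r$. In that event the $r$-part of
$\alpha$ generates the Sylow $r$-subgroup of $\mu_{Q^k-1}$. The norm
map from this group to $\Gamma$ is onto, and $\det s$ is the $m$th
power of the norm of $\alpha$. So the order of $\det s$ in
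$\Gamma/\Gamma^d$ has $r$-part $r^b$.

Such an $s$ exists with this order exactly $r^b$. Take
$\alpha=\alpha_0\gamma$, where $\alpha_0$ generates that Sylow
subgroup. Here $\gamma=1$ if $k$ is a power of $r$. Otherwise $\gamma$
has order $\ell_{k/r}(Q)$ if $k/r\geq3$, and order $q+\ep$ if $k/r=2$.
This is possible because $k/r\geq n/(q+1)$, so that $q$ or $k/r$ is
large. Then $\gamma$ has norm $1$, and the orbit of $\alpha$ has size
$k$.

Suppose that $s'$ gives the same degree. It has the length $n$, so it
has a single part. The second largest length, or its absence, shows
that this part is $(k,m)$. Hence $j(s')=j(s)$ is divisible by $r$, and
the computation of the determinant applies to $s'$.

In the case left aside, $r^b=2$, $n=k$ and $|\Gamma|\equiv2\pmod4$. Let
$s$ consist of the orbits of $\gamma$ and $-\gamma$, where $\gamma$ has
order $\ell_{n/2}(Q)$. Then $\det s=-1$ is not a square in $\Gamma$.
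Any $s'$ giving the same degree has two parts $(n/2,1)$, and $j(s')$ is
even. As $n/2$ is odd, $-1$ interchanges the two orbits. So $\det s'$
is the negative of a square, and is not a square.

\medskip
(iii) If $E=1$, then $\cd(G')=\cd(H)$, and (ii) gives
$|Z(G')|=|Z(H)|$. As $Z(X)$ is cyclic, $G'\cong H$. Suppose that
$E\neq1$, so that the conclusion of (i) holds. The character
constructed in (ii) for $r^b=2$ has $k=2$, so $j(s)=2<d$ and it is
$E$-invariant. Its degree is not in $\cd(S)=\cd(G)$. Hence it is not a
character of $G'$, and $G'\cong S$.
\end{proof}

\section{Symplectic groups}\label{sec-symplectic}

\begin{lemma}\label{symplectic}
Proposition~\ref{key} holds for symplectic groups.
\end{lemma}

\begin{proof}
Here $q$ is odd. By~\cite[Theorem~5.2]{TZ}, the nontrivial irreducible
characters of $X$ of degree less than $q^l-1$ are the four Weil
characters, two of each degree $(q^l\pm1)/2$. The outer diagonal
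automorphism interchanges the two of each degree. Exactly one of these
pairs is trivial on $Z(X)$. If $E\neq1$, then $G$ has neither degree,
although $S$ has one of them. So $E=1$. The presence or absence of the
other degree now shows that $G'\cong H$.
\end{proof}

\section{Orthogonal groups}\label{sec-orthogonal}

Again $q$ is odd. An element $s\in X^*$ is represented by a symplectic
or orthogonal similitude $g$ in dimension $2l$, with multiplier $\nu$,
say. The symplectic or orthogonal factors of $C_s$ come from the
eigenvalues $\pm\sqrt\nu$. They are defined over $\mathbb F_q$ if $\nu$
is a square, and over $\mathbb F_{q^2}$ otherwise. The centralizer of
$s$ is disconnected when $g$ is conjugate to $-g$, or when $g$ is
orthogonal and has both eigenvalues $\pm\sqrt\nu$.

Regard $|C_s|_{p'}$ as the value at $q$ of a product $P_s$ of
cyclotomic polynomials. Suppose that the semisimple degrees of $s$ and
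$s'$ differ by a factor dividing $4$. Then $P_{s'}(q)/P_s(q)$ is a
bounded power of $2$. By Zsigmondy's theorem, each $\Phi_e$ with
$e\geq3$ has the same multiplicity in $P_s$ and $P_{s'}$. In Case II we
even have $P_s=P_{s'}$. We use these two facts throughout the section.

\begin{lemma}\label{odd}
Proposition~\ref{key} holds for $S=\Omega_{2l+1}(q)$.
\end{lemma}

\begin{proof}
Let $g^2=-\nu$. Then $j(s)=2$ and $C_s$ has the single factor
$\GL_l^\eta(q)$, where $\eta=+$ exactly when $-\nu$ is a square. The
central character is trivial exactly when $\nu$ is a square. So the
two degrees
\[
x_\eta=\frac{A}{2|\GL_l^\eta(q)|_{p'}}
\]
belong to different central characters.

Suppose that $x_\eta=u\chi(1)$, with $u\mid2$ and
$\chi\in\mathcal E(s')$. Put $Q=\eta q$, and write
$\{l-1,l\}=\{e,e'\}$ with $e$ odd. Some factor $R$ of $C_{s'}$ has
order divisible by $\Phi_e(Q)$, and its rank is at least $e$. It is not
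symplectic, because $\Phi_e(-Q)$ does not occur. So
$R=\GL_m^\eta(q^k)$ with $k\mid e$. If $l\geq4$, then $\Phi_{e'}(Q)$
must divide $|R|$ too, which gives $k=1$ and $m=l$. If $l=3$, the same
follows from $P_{s'}=P_s$.

Thus $j(s')=2u$, so $u=1$ and $j(s')=2$. A representative $g'$ of $s'$
is therefore conjugate to $-g'$, and $g'^2=-\nu'$. Hence $\chi$ is
moved by the outer diagonal automorphism, and its central character is
determined by $\eta$. The degree $x_\eta$ that lies in $\cd(S)$ now
gives $E=1$, and the other one gives $G'\cong H$.
\end{proof}

\begin{lemma}\label{even}
Proposition~\ref{key} holds for $S=P\Omega_{2l}^\ep(q)$.
\end{lemma}

\begin{proof}
Let $z_0$ generate the kernel of $X\to\Omega_{2l}^\ep(q)$. The
characters in $\mathcal E(s)$ are trivial on $z_0$ exactly when $\nu$
is a square. If $d=4$, let $\lambda_1$ be the central character with
kernel $\langle z_0\rangle$. It corresponds to isometries of nontrivial
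spinor norm.

\medskip
(i) We show that $E=1$. Put $m=\lfloor l/2\rfloor$. Let $g$ be an
isometry whose eigenspaces for $1$ and $-1$ both have dimension $2m$.
If $l$ is odd, let $g^2=-1$ on the remaining plane. The two eigenspaces
have the same type exactly when $d=4$, so $j(s)=d$ in all cases. If
$d=2$, then $s\in S^*$. If $d=4$, the two choices of the common type
give both spinor norms, and so give the central characters $1$ and
$\lambda_1$.

Let $x$ be the semisimple degree of $s$, and suppose that $x=u\chi(1)$
with $u\mid4$ and $\chi\in\mathcal E(s')$. We claim that $P_{s'}=P_s$.
Only Case I needs proof.

Let $e$ be the odd one of $m-1$ and $m-2$, so that $l\leq2e+5<3e$. Both
$\Phi_e$ and $\Phi_{2e}$ have multiplicity $2$ in $P_s$. In a factor of
rank $t$, each has multiplicity at most $\lfloor t/e\rfloor$. So both
bounds are attained in every factor of $C_{s'}$. When $t\geq e$, this
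fails for $\GL_i^\pm(q^k)$ and for orthogonal groups over
$\mathbb F_{q^2}$. An orthogonal factor over $\mathbb F_q$ of rank at
least $2e$ would involve $\Phi_{4e-2}$, which does not divide $P_s$.
Hence $C_{s'}$ has two factors $\SO_{2m_i}^{\eta_i}(q)$ with
$e\leq m_i\leq m+3$, and the others have total rank at most $5$.

A product of cyclotomic polynomials has a unique expression
$\prod(z^h-1)^{n_h}$. For $h>10$ the exponents $n_h$ of $P_s$ and
$P_{s'}$ agree, and they come only from the two orthogonal factors. The
factor $\SO_{2m_i}^{\eta_i}(q)$ contributes
\[
(z^{m_i}-1)^{\eta_i}\prod_{h=1}^{v_i}(z^{2h}-1),\qquad
v_i=\begin{cases}m_i-1&\text{if }\eta_i=+,\\
m_i&\text{if }\eta_i=-.\end{cases}
\]
The exponents with $h>m+3$ determine $v_1$ and $v_2$. What remains is,
for each $i$, either $+1$ at $h=v_i+1$ or $-1$ at $h=v_i$, and this
determines the signs. So $C_s$ and $C_{s'}$ have the same two
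orthogonal factors. The type of a remaining plane is forced by $\ep$,
and the claim follows.

Now $j(s')=ud$, so $u=1$ and $j(s')=d$. Thus $\chi$ lies in a regular
orbit of the outer diagonal automorphisms. Choosing $s\in S^*$, we have
$x\in\cd(G)$, and we conclude that $E=1$.

\medskip
(ii) Let $d=4$. We find a degree that occurs over $\lambda_1$ but not
over the trivial central character, and that occurs only over
$\lambda_1$ if $l\geq5$.

In Case I, use the element of (i) with nontrivial spinor norm. We have
seen that $s'$ is represented by an isometry with the same eigenspaces
for $\pm1$. Since $j(s')=4$, its square is $-1$ on any remaining plane.
So it has the same spinor norm.

In Case II, let $g$ be $-1$ on a plane and $1$ on its orthogonal
complement. Choose the type of the plane so that the spinor norm is
nontrivial. Then $j(s)=2$, and $C_s$ has $(l-1)(l-2)$ positive roots.
If $s'$ gives the same degree, then $P_{s'}=P_s$ and $j(s')=2$. The
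only connected centralizers with this many positive roots are of type
$D_{l-1}$, up to triality if $l=4$. Disconnectedness forces the two
remaining eigenvalues to be $-1$, and $P_{s'}$ determines the type of
their plane. So $s'$ is conjugate to $s$, up to triality if $l=4$.

\medskip
(iii) Let $(l,\ep)\neq(4,+)$. We find a degree that occurs only for
characters nontrivial on $z_0$. Take $\nu$ a nonsquare, and choose $g$
so that $C_s$ consists of $\SO_{2m}^-(q^2)$ and a torus $U$. Here $U$
has rank $1$ if $l$ is odd. If $l$ is even, $U$ is trivial for
$\ep=-$, and is $\GL_1(q)\times\GU_1(q)$ for $\ep=+$. Thus $m\geq2$ and
$l\leq2m+2$.

Let $s'$ give the same degree, and let $R$ be a factor of $C_{s'}$
involving $\Phi_{4m}$. Its rank is at least $2m$. It is not orthogonal
over $\mathbb F_q$, because $\Phi_{4m-2}\nmid P_s$. It is not a general
linear group, because $4m>l$. Suppose that it is a unitary group over
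$\mathbb F_{q^k}$. Then $2m/k$ is an odd integer.

If $m\geq3$, then $\Phi_{4m-4}$ must also divide $|R|$. As $(2m-2)/k$
is not an odd integer, this requires $4m-4\leq l$. So $m=3$, $l=8$ and
$R=\GU_4(q^2)$. But then $\Phi_4$ has multiplicity $4$ in $P_{s'}$ and
$3$ in $P_s$. If $m=2$, we are in Case II and $R=\GU_1(q^4)$. The other
factors must then have $p'$-order $(q^4-1)|U|$ and the same rank as
$U$. No product of factors of that rank has such an order polynomial.

So $R$ is orthogonal over $\mathbb F_{q^2}$, and the multiplier of $s'$
is a nonsquare, as required.

\medskip
(iv) By (i), $\cd(G')=\cd(H)$. Suppose that $(l,\ep)\neq(4,+)$. By (ii)
and (iii), the degree set of a central quotient of $X$ shows whether
$\lambda_1$ is one of its central characters, and whether it has one
that is nontrivial on $z_0$. This determines the quotient, except that
it does not separate the two half-spin groups, which are isomorphic.
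So $G'\cong H$.

If $(l,\ep)=(4,+)$, then (ii) shows that $G'$ is simple exactly when
$H$ is. The other quotients are isomorphic to $\Omega_8^+(q)$ or
$\Spin_8^+(q)$, so Theorem~\ref{main}(i) or (ii) holds.
\end{proof}

\section{Proof of the main result}\label{sec-main}

Lemmas~\ref{linear}, \ref{symplectic}, \ref{odd} and~\ref{even} prove
Proposition~\ref{key}. To verify its hypotheses we need two general
lemmas, the first of which is known.

\begin{lemma}[{\cite[Theorems~2--4, Lemma~5]{BCLP}}]\label{extend}
Every nonabelian simple group $L$ has a nontrivial irreducible
character $\theta$ extending to $\Aut(L)$. One may take $\theta=\St_L$
for groups of Lie type, and $\theta(1)=m-1$ for $A_m$ with $m\geq7$. If
$L^k$ is a minimal normal subgroup of a group $Y$, then
$\theta\times\dots\times\theta$ extends to $Y$.
\end{lemma}

\begin{lemma}\label{module}
Let $L$ run through simple groups of Lie type, of characteristic $p$
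and untwisted rank $l'$, with $|L|\to\infty$. Let $V$ be a noncentral
abelian minimal normal subgroup of a group $Y$ such that $R=Y/V$ is a
perfect central extension of $L$. Then $b(Y)/|L|_p\to\infty$. If
$l'\to\infty$, then $b(Y)\geq c\sqrt{l'}\,|L|_p$.
\end{lemma}

\begin{proof}
The group $W=\Irr(V)$ is a nontrivial irreducible $R$-module. At most
$|\Irr(R_\lambda)|$ irreducible characters of $Y$ lie over
$\lambda\in W$, where $R_\lambda$ is its stabilizer. Summing over
orbits and counting commuting pairs gives
\[
|\Irr(Y)|\leq\frac1{|R|}\sum_{g,h\in R,\ gh=hg}|C_W(g)\cap C_W(h)|.
\]
For $t\geq2$, let $\Delta=\{g\in R:|W:C_W(g)|\leq t\}$. Separating the
pairs in $\Delta\times\Delta$ from the others, we bound the right-hand
side by $|V|(|\Delta|^2/|R|+|\Irr(R)|/t)$.

Let $q'$ be the field parameter of $L$, taken to be the square root of
the field size for Suzuki and Ree groups. By~\cite[Theorem~1.1]{FG} we
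have $|\Irr(R)|\leq27.2\,q'^{\,l'}$, so
$|R|/|\Irr(R)|\geq c|L|_p^2/l'$. Also $|R|\geq|L|>|L|_p^2$. Therefore
\begin{equation}\label{count}
b(Y)^2\geq\frac{|Y|}{|\Irr(Y)|}\geq
c\,|L|_p^2\min\left\{\frac{|L|_p^2}{|\Delta|^2},\ \frac t{l'}\right\}.
\end{equation}

If $\Delta$ contains a noncentral element, then $O(l')$ conjugates of
it generate $R$, by~\cite{GS}. Since $C_W(R)=1$, this gives
$|W|\leq t^{O(l')}$.

If $l'$ is bounded, fix $t$ arbitrarily. As $|W|\to\infty$, eventually
$\Delta\subseteq Z(R)$, so $|\Delta|$ is bounded. Now \eqref{count}
gives the result.

If $l'\to\infty$, take $t=l'^{\,2}$. For $g\in\Delta$, the endomorphism
$g-1$ of $W$ has rank at most $\log_2t$ over the prime field. There are
at most $|W|^{2\log_2t}$ such endomorphisms, and the kernel of the
action is central. So, whether or not $\Delta\subseteq Z(R)$, we have
$|\Delta|\leq2^{O(l'\log^2l')}$. Since $|L|_p\geq2^{l'^2/2}$, the
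minimum in \eqref{count} is $l'$.
\end{proof}

From now on let $\cd(G)=\cd(H)$. Choose $K\unlhd G$ maximal subject to
$\bar G=G/K$ being nonabelian. Then $\bar G'$ is the unique minimal
normal subgroup of $\bar G$.

\begin{lemma}\label{nonsolvable}
The group $\bar G$ is not solvable. Consequently $G'$ is perfect.
\end{lemma}

\begin{proof}
Suppose that it is solvable. By~\cite[Lemma~12.3]{Isaacs}, there is a
prime $r$ such that $\bar G$ is an $r$-group or a Frobenius group with
elementary abelian kernel of order $r^v$.

In the first case, one of the degrees $q^N$ and $x_0$ is prime to $r$.
A character of that degree restricts irreducibly to $K$. Gallagher's
theorem then gives a proper multiple of that degree, contrary to
Lemma~\ref{known}(ii) or Lemma~\ref{maximal}(i).

In the second case, let $J/K$ be the kernel and put $y=|G:J|$. Then
$y\in\cd(G)$ and $y\mid r^v-1$. By~\cite[Theorem~12.4]{Isaacs}, each
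$\psi\in\Irr(J)$ satisfies $y\psi(1)\in\cd(G)$ or $r^v\mid\psi(1)^2$.
So for every $x\in\cd(G)$, either $x$ and $y$ have a common multiple in
$\cd(G)$, or $r^v\mid x^2$. If $r=p$, this contradicts Lemma~\ref{lcm}.

If $r\neq p$, then taking $x=q^N$ gives $y=q^N$, by
Lemma~\ref{known}(ii). It follows that $x_{p'}^2\geq r^v>q^N$ for all
$x\in\cd(S)\setminus\{1,q^N\}$. This is false for the unipotent degrees
\[
\frac{q(q^l-\ep^l)}{q-\ep},\qquad
\frac{q(q^l-1)(q^{l-1}-1)}{2(q+1)},\qquad
\frac{q(q^l-\ep)(q^{l-2}+\ep)}{q^2-1},
\]
which belong respectively to $\PSL_n^\ep(q)$, to $\PSp_{2l}(q)$ and
$\Omega_{2l+1}(q)$, and to $P\Omega_{2l}^\ep(q)$.

As $K$ was arbitrary, all solvable quotients of $G$ are abelian.
\end{proof}

For a simple group $L$ of Lie type in characteristic $p$, let
$\omega(L)$ be the largest $h$ such that $\Phi_h(p)$ occurs in its
order formula, and let $\rho(L)$ be its twisted rank. The order
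formulas show that, in every type,
\begin{equation}\label{artin}
|L|_p=p^{\rho(L)\omega(L)/2}.
\end{equation}

\begin{lemma}\label{top}
The group $L=\bar G'$ is simple of Lie type in characteristic $p$.
Moreover $|L|_p=q^N$, and $|L|$ divides $|X|$.
\end{lemma}

\begin{proof}
Write $\bar G'=L^k$ with $L$ simple, and take $\theta$ as in
Lemma~\ref{extend}. Then $\theta(1)^k\in\cd(X)$. Inducing from the
normalizer of one factor gives $k\theta(1)\in\cd(X)$. Hence
$k=O(l^2\log q)$ and $\theta(1)\geq q^l/(4k)\geq q^{l/2}$. In
particular $|L|\to\infty$. If $L=A_m$, then $b(L)\geq2^{m-1}>|X|$
(see~\cite[Lemma~2.3]{Nguyen}). So $L$ is of Lie type, and
$\theta=\St_L$.

Suppose that its characteristic is not $p$. By Lemma~\ref{known},
$\theta(1)^k\leq2q^l\leq8k\theta(1)$, so $k=1$. All degrees of $\bar G$
are then at most
\[
|\Out(L)|\,b(L)\leq\theta(1)^{1+o(1)}\leq q^{6l/5}.
\]
Thus $|\cd(\bar G)|\leq3$, and $\bar G$ is solvable
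by~\cite[Theorem~12.15]{Isaacs}, a contradiction.

So the characteristic is $p$, and $|L|_p^k=q^N$. Simple groups of Lie
type have characters of defect zero for every prime~\cite{Willems}.
Hence $|L|^k$ divides $|X|$. It remains to rule out $k\geq2$.

Consider Case II, and let $l'$ be the untwisted rank of $L$. Since $L$
has a nontrivial degree at most $|L|_p^{O(1/l')}$, the group $\bar G$
has one at most $k|\Out(L)|\,|L|_p^{O(1/l')}$. By Lemma~\ref{known}(i),
$l'$ is bounded. So $L$ has an irreducible character $\phi\neq\St_L$ of
degree $(1+o(1))|L|_p$. A character of $\bar G$ over
$\St_L\times\dots\times\St_L\times\phi$ has degree at least
$k(1+o(1))q^N$. Hence $k=1$.

Consider Case I, and suppose that $k\geq2$. From $|L|>|L|_p^2$ we get
$|X|/|L|^k<q^l$. Put $e_0=\omega(S)/f$. There are at least $l/5$
integers $e>e_0/2$ for which $\Phi_e(q)$ occurs exactly once in $A$.
Let $r$ be a prime modulo which $q$ has such an order $e$, and let $h$
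be the order of $p$ modulo $r$. Then
\[
|X|_r=(q^e-1)_r\leq f_r(p^h-1)_r.
\]
If $r$ divides $|L|$, then $(p^h-1)_r^2$ divides $|L|^k$. In that case
$(p^h-1)_r\leq f_r$ and $|X|_r\leq f_r^2$.

For each of our $e$, these primes contribute at least
$\Phi_e(q)/e\geq q^{\varphi(e)}/(4e)\geq q^{\sqrt l/2}$ to $|X|$.
Therefore $|X|/|L|^k\geq q^{l\sqrt l/10}/f^2>q^l$, a contradiction.
\end{proof}

\begin{lemma}\label{derived}
The group $G'$ is a perfect central extension of $S$.
\end{lemma}

\begin{proof}
(i) Put $M=G'\cap K$, so that $G'/M\cong L$. We show that $M=Z(G')$.
If a chief factor of $G'$ inside $M$ were nonabelian, then
Lemma~\ref{extend} and Gallagher's theorem would give a degree of $G'$
that is a proper multiple of $\St_L(1)=q^N$. This is impossible, so $M$
is solvable.

Suppose that $[M,G']\neq1$. Choose a chief factor $V=[M,G']/M_1$ of
$G'$, and put $Y=G'/M_1$. Then $Y/V$ is a perfect central extension of
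$L$. The second center of the perfect group $Y$ equals its center, so
$V$ is not central. Hence Lemma~\ref{module} applies, and in Case II it
gives $b(Y)>b(X)$.

Since $|L|$ divides $|X|$, Zsigmondy's theorem gives
$\omega(L)\leq\omega(S)$. So $\rho(L)\geq\rho(S)\geq l/2$ by
\eqref{artin}. In Case I we therefore get
$b(Y)\geq c\sqrt l\,q^N>b(X)$. In both cases this contradicts
$b(Y)\leq b(G)$.

\medskip
(ii) We show that $L\cong S$. Put $C=C_G(G')$. Then $G/G'C$ embeds in
$\Out(L)$, and $C'\leq Z(G')\leq Z(C)$. So every degree of $G$ divides
$|\Out(L)|\chi(1)\phi(1)$ for some $\chi\in\Irr(G')$ and
$\phi\in\Irr(C)$, and all prime divisors of $\phi(1)$ divide $|Z(G')|$.
As $|Z(G')|$ divides $|\Out(L)|$, the characters of defect zero of $S$
give
\begin{equation}\label{sylow}
|S|_r\leq|L|_r\leq|X|_r\qquad\text{for all primes } r\nmid|\Out(L)|.
\end{equation}
If $\omega(S)>\omega(L)$, the prime $\ell_{\omega(S)}(p)$ violates
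\eqref{sylow}. So $S$ and $L$ have the same $\omega$, and by
\eqref{artin} the same $\rho$.

In Case I, $L$ is classical, and \eqref{sylow} gives $|S|_r=|L|_r$ for
$r=\ell_h(p)$ whenever $h\geq\omega/2$. In particular the second
largest index $\omega_2$ in the order formula is the same for both
groups. It is given by the following table.
\[
\begin{array}{lc}
\text{Group}&\omega/(\omega-\omega_2)\\\hline
\PSL_{\rho+1},\ P\Omega_{2\rho+2}^-&\rho+1\\
\PSU_{2\rho+1}&\rho+1/2\\
\PSp_{2\rho},\ \Omega_{2\rho+1}&\rho\\
\PSU_{2\rho}&\rho-1/2\\
P\Omega_{2\rho}^+&\rho-1\\\hline
\end{array}
\]
Within a type, $\omega$ determines the field. The groups in the first
row are then $\PSL_{\rho+1}(q_1^2)$ and $P\Omega_{2\rho+2}^-(q_1)$ for
some $q_1$. The orders of their simply connected covers have ratio
$(q_1^{\rho+1}-1)/(q_1^2-1)$, so $\ell_{\omega/2}(p)$ separates them.

In Case II we may assume that the type of $L$ is fixed. Over each of
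its central characters, $G'$ has a degree at least
$(|L|/|\Irr(G')|)^{1/2}\geq cq^N$. So the degrees $\phi(1)$ are
bounded. As $|S|$ is the least common multiple of $\cd(S)$, we get
$|S|=O(|L|\log q)$.

Since the values of $\omega$ agree, the orders of $X$ and of the simply
connected cover of $L$ are fixed monic polynomials in one power $z$ of
$p$, with $z\to\infty$. The second polynomial divides the first,
because $|L|$ divides $|X|$. They have the same degree by the last
estimate, so they are equal. Write this polynomial as a power of $z$
times $\prod(z^h-1)^{n_h}$. For the least $h$ with $n_h\neq0$, the
number $z^h$ is the square of the field parameter. So $L$ also has
parameter $q$, and the order formulas determine its type, up to
interchanging $B_l$ and $C_l$.

In both cases, either $L\cong S$, or the two groups are
$\PSp_{2l}(q)$ and $\Omega_{2l+1}(q)$ with $q$ odd and $l\geq3$. In the
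latter situation we use Lemma~\ref{known}(i). If $L$ is symplectic,
$\bar G$ has a nontrivial degree at most $f(q^l+1)$, which is too small
for $X$. If $S$ is symplectic, its degree $(q^l\pm1)/2$ is smaller than
every nontrivial degree of $G'$, and hence of $G$. So $L\cong S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\cd(G)=\cd(H)$. By Lemma~\ref{derived}, $G'$ is a quotient of $X$.
By Lemma~\ref{maximal}(i), every $\chi\in\Irr(G')$ of degree $x_0$
extends to $G$. Lemma~\ref{maximal}(iii) now shows that $G$ induces
only inner-diagonal automorphisms on $S$.

Let $h\in C_G(G')$ and $g\in G$, so that $[h,g]\in Z(G')$. In an
extension of such a $\chi$, the element $h$ acts as a scalar, and so
$[h,g]$ acts trivially. By Lemma~\ref{maximal}(ii), every irreducible
character of $Z(G')$ is therefore trivial on $[h,g]$. Hence
$C_G(G')=Z(G)$, and Proposition~\ref{key} gives one of (i)--(iii).

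Conversely, $\cd(G)=\cd(G')$ in (i) and (ii). Every irreducible
character of $\Spin_8^+(q)$ is trivial on one of its three central
involutions, and triality permutes these transitively. So
$\cd(\Spin_8^+(q))=\cd(\Omega_8^+(q))$. In (iii), Clifford theory and
Theorem~\ref{family} give $\cd(G)=\cd(S.2)=\cd(S)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Alternating groups and exceptional groups of Lie type satisfy Huppert's
conjecture~\cite{BTZ,TV}, and there are finitely many sporadic groups.
So we may assume that Theorem~\ref{main} applies. If $H$ is simple,
then (ii) cannot occur, and (i) says that $G\cong H\times Z(G)$. This
proves (a). In (b), case (ii) is possible with $|G|=|H|$ only if
$H=\Spin_8^+(q)$, and case (iii) has $|G|>|H|$. So (i) holds, and
$G=G'\cong H$.
\end{proof}

\end{document}
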